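\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conj}{Conjecture}
\newtheorem*{open}{Open Problem}
\numberwithin{equation}{section}

\begin{document}

\title[Stability of the Kaluza--Klein monopole]{Asymptotic stability of the Kaluza--Klein monopole and final states in biaxial Bianchi IX symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the vacuum Einstein equations in $4+1$ dimensions with biaxial Bianchi IX symmetry. We prove that the Kaluza--Klein monopole is asymptotically stable under perturbations which are small in an unweighted norm, scale critical at the center. For data of any size, we prove that a solution which is global in polar time converges either to the monopole or, outside the horizon, to a static black hole.
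\end{abstract}

\maketitle

\section{Introduction}

We consider Ricci flat Lorentzian metrics on $\R\times\R^4$ with symmetry group $SU(2)\times U(1)$. This is the biaxial Bianchi IX class of \cite{BCS}. Let $\sigma_j$ be the standard left invariant forms on $\mathbb S^3$, so that $\frac14\sum\sigma_j^2$ is the unit round metric. In polar coordinates we have
\begin{equation}\label{metric}
g=-n^2dt^2+\alpha^{-2}dr^2+a^2(\sigma_1^2+\sigma_2^2)+c^2\sigma_3^2,\qquad a=\tfrac r2e^{B},\quad c=\tfrac r2e^{-2B},
\end{equation}
where $n>0$, $\alpha>0$ and $B$ depend on $(t,r)$. With $\kappa=n\alpha$ and $P(B)=\frac13(4e^{-2B}-e^{-8B})$, the Einstein equations are
\begin{equation}\label{E}
\begin{aligned}
&\partial_t(\kappa^{-1}r^3B_t)=\partial_r(\kappa r^3B_r)+\frac{\kappa r}{2\alpha^2}P'(B),
&& r\kappa_r=2\kappa\Big(\frac{P}{\alpha^2}-1\Big),\\
&\partial_r(r^2\alpha^2)=2rP-2r^3\alpha^2(B_r^2+\kappa^{-2}B_t^2),
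&&\alpha_t=-2r\alpha B_tB_r.
\end{aligned}
\end{equation}
We are interested in solutions whose Hopf circles have finite length at infinity. After rescaling, this means that $c\to1$ as $r\to\infty$.

The relevant static solutions are, for $k\ge0$ and $\rho>2k$,
\begin{equation}\label{gk}
g_k=-\Big(1-\frac{2k}\rho\Big)dt^2+H\Big(\frac{d\rho^2}{1-2k/\rho}+\rho^2(\sigma_1^2+\sigma_2^2)\Big)+\frac{\sigma_3^2}{H},
\end{equation}
where $H=1+(\sqrt{1+k^2}-k)/\rho$. The metric $g_0$ is the Kaluza--Klein monopole of Gross--Perry \cite{GP} and Sorkin \cite{So}. It is the product of the time axis with the self-dual Taub--NUT metric, and it is smooth and complete. For $k>0$, $g_k$ is the exterior of a black hole \cite{DM,IM}. We denote the radius of its horizon by $r_k$, and set $r_0=0$.

\begin{open}
Describe the long time behavior of the solutions to \eqref{E} which have a regular center and the asymptotics of the monopole.
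\end{open}

A priori there are four possibilities.
\begin{itemize}
\item \emph{Type 1:} the solution converges to the monopole.
\item \emph{Type 2:} the solution converges to a black hole $g_k$ in the region $r>r_k$.
\item \emph{Type 3:} the solution breaks down at a finite value of $t$. One expects this for naked singularities.
\item \emph{Type 4:} the solution is global in $t$ and does something else. For instance it oscillates forever, or it approaches a static solution with scalar hair.
\end{itemize}

Bizo\'n, Chmaj and Gibbons \cite{BCG} studied this problem by linear analysis and numerical simulation. They observed Type 1 behavior for small perturbations and Type 2 behavior for large ones. Their work leads to the following.

\begin{conj}
The monopole is asymptotically stable in the class \eqref{metric}.
\end{conj}

To our knowledge, no nonlinear stability theorem for the monopole was available in any symmetry class. The closest results concern other backgrounds. For the five dimensional Schwarzschild metric, Dafermos and Holzegel \cite{DH} proved orbital stability in the triaxial class, and Holzegel \cite{Ho} proved asymptotic stability in the biaxial class. Products of Minkowski space with a compact factor are treated without symmetry in \cite{ABWY,HSW}. Among self-dual solitons in gauge theory, the abelian Higgs vortex was recently shown to be asymptotically stable under equivariant perturbations \cite{LPPSS}.

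We prove the conjecture, and we classify the final states for large data.

\begin{theorem}
All small perturbations of the monopole in the class \eqref{metric} are causally geodesically complete and of Type 1. There are no solutions of Type 4, whatever the size of the data.
\end{theorem}

Precise statements are given in Section~\ref{s:setup}. Smallness is measured at the level of two derivatives of the metric in $L^2$. This is the scale invariant regularity in four space dimensions, and no weights are used at infinity. The second statement is an analogue of Christodoulou's theorem \cite{Ch} on the final state of a self-gravitating scalar field. We do not exclude Type 3 for large data, and we do not treat perturbations outside the class \eqref{metric}.

The starting idea comes from the work of Bejenaru, Krieger and Tataru \cite{BKT} on equivariant wave maps, and goes back to \cite{GKT}. One measures the solution by a first order expression, the \emph{gauge derivative}, which vanishes on the whole soliton family. The solution is then recovered by integrating an ODE from infinity. Here the gauge derivative measures the failure of self-duality. It makes the mass constraint quadratic and positive, and it factors the linearized operator. The same positivity rules out scalar hair for large data. Mass bounds for such asymptotics are known in much greater generality \cite{GiP,Mi}, but we need a quasilocal form. The principle that solutions without radiation are static is familiar from \cite{Ch,DKM}.

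\subsection{Notations}
We write $A\les A'$ for $A\le CA'$, and $A\approx A'$ if also $A'\les A$. We set $\la s\ra=1+s$. Lebesgue and Sobolev norms are taken with respect to $ds$, where $s$ is the coordinate introduced below. Primes on $P$, $W$, $\gamma$ denote derivatives in $B$.

\section{The gauge derivative and linearizations}

Let
\[
W(B)=\frac{4e^{-B}-e^{-4B}}3,\qquad \gamma(B)=-\frac{W'}{2W}=\frac{2(e^{3B}-1)}{4e^{3B}-1}.
\]
Then $P=W^2(1-\gamma^2)$, $\gamma(0)=0$ and $\gamma'(0)=2$. Also $\gamma'>0$ where $W>0$. The monopole has $n=1$, and its profile $B_0$ solves the self-duality equations
\[
r\partial_rB_0=\gamma(B_0),\qquad \alpha=W(B_0).
\]
We measure the failure of these two equations by $w$ and $\mu$, and the velocity by $v$:
\begin{equation}\label{wdef}
w=rB_r-\gamma(B),\qquad v=r\kappa^{-1}B_t,\qquad \chi=\frac{W(B)^2}{\alpha^2},\qquad \mu=\chi-1.
\end{equation}
The function $w$ is the gauge derivative.

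We write $\gamma=\gamma(B)$ and $\lambda=2\chi(1-\gamma^2)$. A subscript $0$ on $W,\gamma,\gamma',\lambda$ means evaluation at the monopole. Let $s=s(r)$ be the distance to the center in $g_0$, and let $\ell=\partial_s\log r=W_0/r$. In terms of the coordinate $\rho$ of $g_0$,
\[
e^{3B_0}=1+\rho,\quad r^3=8\rho^{\frac32}(1+\rho)^{\frac12},\quad \frac{d\rho}{ds}=\sqrt{\frac\rho{1+\rho}},\quad \ell=\frac{4\rho+3}{6\rho^{1/2}(1+\rho)^{3/2}}.
\]
In particular $s\ge\sqrt{\rho(1+\rho)}$. Setting $\Lambda=\ell r^{3/2}$, we have
\begin{equation}\label{bg}
\tfrac12\le s\ell\les1,\qquad r^3\approx\frac{s^3}{\la s\ra},\qquad \Lambda^2\approx\frac s{\la s\ra},\qquad \partial_s\log\ell=\ell(\lambda_0-3).
\end{equation}
Finally, let
\[
b=B-B_0,\qquad \phi=r^{3/2}b,\qquad \theta=\kappa/W_0,\qquad \eta=\partial_s\log\theta,\qquad D=\theta^{-1}\partial_t.
\]
Note the commutation rule
\begin{equation}\label{comm}
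D\partial_s=(\partial_s+\eta)D.
\end{equation}

We substitute \eqref{wdef} in \eqref{E}, using $P'/(2W^2)=-\gamma\gamma'-2\gamma(1-\gamma^2)$. This gives the system
\begin{align}
Db&=\ell v, & b_s&=\ell(w+\gamma-\gamma_0),\label{eb}\\
Dv&=w_s+\ell(\lambda+\gamma')w-\ell\mu\gamma\gamma', & Dw&=v_s+\ell(\lambda-3-\gamma')v,\label{evw}\\
D\mu&=4\ell\chi vw, & \mu_s&=2\ell\chi(v^2+w^2)-\ell\lambda\mu,\label{emu}
\end{align}
together with
\begin{equation}\label{eeta}
\eta=\ell(\lambda-\lambda_0)=2\ell\big(\mu(1-\gamma^2)+\gamma_0^2-\gamma^2\big).
\end{equation}

The constraints \eqref{emu} contain no terms linear in $(v,w)$. Since $\partial_s\log(\ell r^3\theta)=\ell\lambda$, the second one integrates to
\begin{equation}\label{mass}
\ell r^3\theta\mu=2\int_0^s\theta\chi\Lambda^2(v^2+w^2)\,ds
\end{equation}
if the center is regular. A priori this holds on the largest interval $[0,s_1)$ where $W>0$. There it gives $\mu\ge0$, that is $W\ge\alpha$. Since $\alpha>0$, it follows that $s_1=\infty$. Thus \eqref{wdef} makes sense for data of any size, and
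\begin{equation}\label{pos}
W(B)\ge\alpha>0.
\end{equation}

Eliminating $v$ and $w$, we obtain the wave equation
\begin{equation}\label{beq}
D^2b-b_{ss}-3\ell b_s-\ell^2\big(G(b,s)-G(0,s)\big)=\eta b_s+\ell^2\mu G(b,s),
\end{equation}
where
\[
G(b,s)=2(1-\gamma^2)(\gamma_0-\gamma)-\gamma\gamma'.
\]
For small $b$, the functions $\gamma'$ and $G$ are $O(\la s\ra^{-1})$, and so are all their derivatives with respect to $\partial_b$ and $s\partial_s$. Moreover $|\gamma|+|G|\les|b|+s^2$.

The linearization of $\Lambda w$ is $L\phi$, where $L=\partial_s-\ell(\frac32+\gamma_0')$. The linearization of \eqref{beq} is
\[
\phi_{tt}+L^*L\phi=0,\qquad L^*L=-\partial_s^2+V.
\]
The kernel of $L$ is spanned by $r^{3/2}\gamma_0$, which is a multiple of $\psi=\rho^{7/4}(1+\rho)^{1/4}(4\rho+3)^{-1}$. This mode changes the length of the circle at infinity and grows like $s$, so no modulation is needed. From $V=\psi_{ss}/\psi$ we compute
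\[
V=\frac{128+144y+48y^2-5y^3}{16\rho(4\rho+3)^2},\qquad y=\frac1{1+\rho}.
\]
The function $\rho V$ is decreasing, and $\rho_s/\rho\ge1/s$. Hence $V$ is repulsive:
\begin{equation}\label{Vrep}
V\approx s^{-2}\la s\ra^{-1},\qquad -sV_s\ge V.
\end{equation}

\subsection{Setup of the problem}\label{s:setup}

We call a solution on a time interval $I$ \emph{regular} if the following hold.
\begin{itemize}
\item $B/r^2$, $\alpha$ and $n$ are smooth functions of $(t,r^2)$, and $\alpha(t,0)=1$.
\item $v,w\in C(I;H^j(1,\infty))$ for all $j$.
\item $b\to0$, $\mu=O(s^{-1})$ and $n\to1$ as $s\to\infty$, locally uniformly in $t$.
\end{itemize}
Regular data consist of a pair $(B,v)$ with these properties at $t=0$, where $\alpha$ and $\kappa$ are determined by the two radial equations in \eqref{E}.

The local theory follows from the standard energy method, for the following reason. The function $u=B/r^2$ solves
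\[
(\kappa^{-1}\partial_t)^2u=u_{rr}+\frac{5+\lambda}ru_r+\frac1{r^2}\Big((4+2\lambda)u+\frac{P'(r^2u)}{2r^2\alpha^2}\Big).
\]
We have $\lambda=2+O(r^4)$, $\alpha=1+O(r^4)$ and $P'(B)=-16B+O(B^2)$. So the singular zero order terms cancel, and near the center this is a nonsingular radial wave equation on $\R^{8+1}$. Away from the center, \eqref{evw} is symmetric hyperbolic. The coefficients are found by radial integration, with no loss of derivatives, and the equation for $\alpha_t$ follows from the other three.

Thus regular data have a unique regular solution on a maximal interval $[0,T^*)$. Moreover $T^*=\infty$ if $b$, $\mu$, $\theta-1$ stay small and
\begin{equation}\label{cont}
\|(u,Du)\|_{C^{10}(\{r\le1\}\subset\R^8)}+\|(v,w)\|_{H^{10}(r\ge1/2)}
\end{equation}
stays bounded on bounded time intervals.

We define the mass function and the total excess mass by
\[
m=\ell r^3\log\chi,\qquad \cM=\lim_{s\to\infty}m=2\int_0^\infty\theta\chi\Lambda^2(v^2+w^2)\,ds.
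\]
Since $Dm=4\Lambda^2vw$ vanishes at infinity, $\cM$ is conserved. The \emph{Bondi mass} of an outgoing radial null ray which reaches infinity is the limit of $m$ along the ray. Both masses are normalized to vanish on the monopole.

\begin{theorem}\label{t:small}
There is $\eps_0>0$ with the following property. Suppose that regular data satisfy
\[
\eps:=\|\Lambda v(0)\|_{H^1}+\|\Lambda w(0)\|_{H^1}\le\eps_0.
\]
Then the solution is regular for all $t\in\R$, it is causally geodesically complete, and
\begin{equation}\label{main}
\sup_t\|\Lambda(v,w)\|_{H^1}^2+\int_\R\int_0^\infty\frac{v^2+w^2+b^2}{s^2}\,ds\,dt\les\eps^2.
\end{equation}
As $t\to\pm\infty$, the functions $B-B_0$, $n-1$ and $\alpha/W_0-1$ tend to zero uniformly in $r\ge0$. The Bondi mass tends to zero at late times.
\end{theorem}

\begin{theorem}\label{t:large}
Let $g$ be any regular solution on $[0,\infty)$. Its Bondi mass is well defined and nonincreasing. Denote the final value by $\cM_\infty$, and define $k\ge0$ by
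\begin{equation}\label{Mk}
\cM_\infty=\tfrac83\big(3k+\sqrt{1+k^2}-1\big).
\end{equation}
Then, as $t\to\infty$, the functions $B$, $\log n$, $\log\alpha$ converge to those of $g_k$, uniformly in $r\ge r_*$ for every $r_*>r_k$.
\end{theorem}

Section~\ref{s:lin} contains a local energy estimate for perturbations of $\partial_t^2+L^*L$. In Section~\ref{s:trans} we recover the metric from $(v,w)$. In Section~\ref{s:nl} we prove \eqref{main} and global existence. Sections~\ref{s:static} and~\ref{s:final} prove Theorem~\ref{t:large}. The proof of Theorem~\ref{t:small} is completed in Section~\ref{s:concl}.

\section{Linear estimates for the wave equation}\label{s:lin}

On a time interval, define
\[
\|\Phi\|_{LE}^2=\sup_t\int\Big((D\Phi)^2+\Phi_s^2+\frac{\Phi^2}{s^2}\Big)ds+\iint\Big(\frac{(D\Phi)^2+\Phi_s^2}{\la s\ra^2}+\frac{\Phi^2}{s^3\la s\ra}\Big)ds\,dt,
\]
and let $LE^*=L^1_tL^2_s+\la s\ra^{-1}L^2_tL^2_s$.

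\begin{lemma}\label{l:lin}
Let $\delta$ be small. Assume that $|\theta-1|\le\delta$, that $|\eta|\le\delta\la s\ra^{-2}+h(t)$ with $\|h\|_{L^1}\le\delta$, and that
\[
|U-V|+s|\partial_s(U-V)|+s|DU|\le\delta V.
\]
Let $\Phi$ have finite energy, with $r^{-7/2}\Phi$ smooth up to the center. Then on $[T_0,T]$
\[
\|\Phi\|_{LE}\les\|(D\Phi,\Phi_s)(T_0)\|_{L^2}+\|F\|_{LE^*},\qquad F=(D^2-\partial_s^2+U)\Phi.
\]
\end{lemma}

\begin{proof}
The energy identity is
\[
\tfrac12\partial_t\big((D\Phi)^2+\Phi_s^2+U\Phi^2\big)=\partial_s(\theta\Phi_sD\Phi)+\theta FD\Phi+\tfrac12\theta(DU)\Phi^2.
\]
With $f=2-\la s\ra^{-1}$, the Morawetz identity is
\[
\begin{split}
\partial_t(f\Phi_sD\Phi)={}&\tfrac12\partial_s\big[\theta f\big((D\Phi)^2+\Phi_s^2-U\Phi^2\big)\big]
-\tfrac12\theta\big[f_s\big((D\Phi)^2+\Phi_s^2\big)-(fU)_s\Phi^2\big]\\
&+\tfrac12\theta\eta f\big((D\Phi)^2-\Phi_s^2+U\Phi^2\big)+\theta f\Phi_sF.
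\end{split}
\]
We have $f_s=\la s\ra^{-2}$ and $sf_s\le f/3$. So \eqref{Vrep} gives $-(fU)_s\gtrsim s^{-3}\la s\ra^{-1}$. We integrate both identities and use Hardy's inequality. The terms containing $DU$ or $\eta$ contribute $O(\delta\|\Phi\|_{LE}^2)$ and are absorbed. The terms containing $F$ contribute $O(\|F\|_{LE^*}\|\Phi\|_{LE})$.
\end{proof}

\section{The transition between $w$ and the metric}\label{s:trans}

In this section the time is fixed. We write the radial equation in \eqref{eb} as
\begin{equation}\label{Gam}
b_s=\ell(w+\Gamma b),\qquad \Gamma=\int_0^1\gamma'(B_0+\tau b)\,d\tau>0,
\end{equation}
or equivalently as
\begin{equation}\label{wphi}
\Lambda w=\phi_s-\ell\big(\tfrac32+\Gamma\big)\phi.
\end{equation}
Since $\partial_s|b|\ge-\ell|w|$ and $b(\infty)=0$, we have
\begin{equation}\label{binf}
|b(s)|\le\int_s^\infty\ell|w|.
\end{equation}

The far region is controlled by the mass alone.

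\begin{lemma}\label{l:far}
There is $S=S(\cM)$ such that every regular solution of mass $\cM$ satisfies, for $s\ge S$,
\[
|b|\les s^{-\frac12},\quad \mu+|\theta-1|\les s^{-1},\quad|\eta|\les s^{-2},\quad\|(v,w,b)\|_{L^2(S,\infty)}\les1.
\]
The constants depend only on $\cM$.
\end{lemma}

\begin{proof}
Suppose that $\frac12\le\theta\le2$ on $[s,\infty)$, with $s$ large. Then \eqref{mass} gives the bounds for $\mu$ and $(v,w)$ there. The bounds for $b$ follow from \eqref{binf}, by the Cauchy--Schwarz and Hardy inequalities. Since $|\gamma-\gamma_0|\les|b|/s$, \eqref{eeta} gives $|\eta|\les s^{-2}$, and so $|\theta-1|\les s^{-1}$. We conclude by continuity from $s=\infty$.
\end{proof}

For small data we also need the center. Set
\[
X^2=v^2+w^2+b^2+\mu,\qquad \cD=\int_0^\infty\frac{v^2+w^2+b^2}{s^2}\,ds.
\]
Fix $s_0\in(0,\frac12)$ such that $s\ell\Gamma\ge\frac32$ whenever $s\le s_0$ and $b$ is small.

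\begin{lemma}\label{l:trans}
Let $\delta=\|\Lambda(v,w)\|_{H^1}$ be small. Then
\begin{gather}
X+\la s\ra^{\frac12}|b|+|\theta-1|+s|\eta|\les\delta,\qquad \la s\ra\mu+\int_0^1\frac{X^2}s\,ds\les\delta^2,\label{t1}\\
\|\phi_s\|_{L^2}+\|\phi/s\|_{L^2}\les\delta,\label{t2}\\
\int_0^1\frac{b^2}{s^2}\,ds\les\int_0^1\frac{w^2}{s^2}\,ds+\int_{s_0}^1b^2\,ds,\label{t3}\\
\int_0^\infty\frac{X^2}{s^2}\,ds+\sup_{s\le1}\frac{b^2+\mu}s\les\cD,\qquad |\eta|\les\delta\la s\ra^{-2}+1_{s\le1}\cD,\label{t4}\\
\sup_{s\le1}s^{-\frac12}X^2\les\delta\cD^{\frac12},\qquad \|s^{-\frac32}X^3\|_{L^2(0,1)}\les\delta\cD.\label{t5}
\end{gather}
\end{lemma}

\begin{proof}
Let $f$ be $v$ or $w$. By \eqref{bg} and Hardy's inequality,
\begin{equation}\label{fvw}
|f|\les\delta,\qquad \int_0^1\big(sf_s^2+s^{-1}f^2\big)\,ds\les\delta^2.
\end{equation}
For $s\ge s_0$ the bound for $b$ follows from \eqref{binf}. For $s\le s_0$, as long as $b$ is small, \eqref{Gam} gives
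\[
|b(s)|\les s^{\frac32}|b(s_0)|+\int_s^{s_0}\Big(\frac sx\Big)^{\frac32}|w(x)|\,\frac{dx}x.
\]
Hence $b$ stays small. Young's inequality in $L^2(ds/s)$ now gives \eqref{t3}, as well as \eqref{fvw} for $f=b$.

For \eqref{t2}, multiply \eqref{wphi} by $\phi/s$ and integrate. The boundary terms vanish, since $sb^2\to0$ by \eqref{binf}. The resulting coefficient of $\phi^2/s^2$ is $s\ell(\frac32+\Gamma)-\frac12\ge\frac14$.

Next, by \eqref{emu} the function $\nu=\mu/\chi$ solves
\[
\nu_s+2\ell(1-\gamma^2)\nu=2\ell(v^2+w^2)/\chi.
\]
Here $\chi\ge1$ and $2\ell(1-\gamma_0^2)=\partial_s\log(\ell r^3)$. The bounds for $b$ give $\int\ell|\gamma^2-\gamma_0^2|\,ds\les\delta$. It follows that $\nu$ is small, and
\[
\mu\approx\nu\les\frac{\la s\ra}{s^2}\int_0^s\Lambda^2(v^2+w^2).
\]
With Fubini's theorem, this yields all the bounds for $\mu$ in \eqref{t1} and \eqref{t4}. The bound for $b^2/s$ follows by integrating its derivative from $0$, since $s|b_s|\les|w|+|b|$. The bounds for $\eta$ and $\theta$ then follow from \eqref{eeta}.

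Finally, for $f=v,w,b$ we integrate
\[
|\partial_s(s^{-\frac12}f^2)|\les|s^{-1}f|\big(|s^{\frac12}f_s|+|s^{-\frac12}f|\big)
\]
and use \eqref{fvw}. Together with $\mu\les\min(\delta^2,s\cD)$, this gives the first bound in \eqref{t5}. Multiplying by $\|X/s\|_{L^2}$ gives the second.
\end{proof}

\section{The nonlinearity in the $b$ equation}\label{s:nl}

The goal of this section is the following.

\begin{proposition}\label{p:global}
Under the hypothesis of Theorem~\ref{t:small}, the solution is global and satisfies \eqref{main}.
\end{proposition}

By time reversal it suffices to consider $t\ge0$. For $T<T^*$ let
\[
\cN^2=\sup_{[0,T]}\|\Lambda(v,w)\|_{H^1}^2+\int_0^T\cD\,dt.
\]
We will show that if $\cN$ is small, then
\begin{equation}\label{boot}
\cN^2\les\eps^2+\cN^3.
\end{equation}
By continuity in $T$, this gives $\cN\les\eps$ on $[0,T^*)$.

\subsection{The source terms}\label{s:src}

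We apply Lemma~\ref{l:lin} to $\phi$ and to $\Phi=D\phi=\Lambda v$. By \eqref{beq} and \eqref{comm},
\begin{equation}\label{two}
(D^2-\partial_s^2+U_0)\phi=F_0,\qquad (D^2-\partial_s^2+U_1)\Phi=3\eta\Phi_s+F_1,
\end{equation}
where
\begin{gather*}
U_0=V-\ell^2\Big(\frac{G(b,s)-G(0,s)}b-G_b(0,s)\Big),\qquad U_1=V-\ell^2\big(G_b(b,s)-G_b(0,s)\big),\\
F_0=r^{\frac32}(\eta b_s+\ell^2\mu G),\qquad
F_1=\big(\eta_s+2\eta^2-\tfrac32\ell\eta\big)\Phi+r^{\frac32}\big(b_sD\eta+\ell^2D(\mu G)\big).
\end{gather*}
Equations \eqref{eb} and \eqref{emu} give
\[
s|b_s|+s|Db|\les X,\qquad s|\mu_s|+s|D\mu|\les X^2.
\]
In view of the bounds for $G$ and Lemma~\ref{l:trans}, the hypotheses of Lemma~\ref{l:lin} hold for both potentials, with $\delta\approx\cN$.

From \eqref{eeta} we also get
\begin{align*}
s^{-1}|\eta|+|\eta_s|+|D\eta|&\les s^{-2}X^2+X, && s\le1,\\
|\eta|\les\cN s^{-2},\qquad|\eta_s|+|D\eta|&\les s^{-2}X, && s\ge1.
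\end{align*}
We use $|G|\les X+s^2$ for $s\le1$, and $|G|+|G_b|\les s^{-1}$ for $s\ge1$. This gives
\[
|F_0|+|F_1|\les 1_{s\le1}s^{-\frac32}X^3+\cN\la s\ra^{-2}X.
\]
By \eqref{t5}, the first term is $O(\cN^3)$ in $L^1L^2$. By \eqref{t4}, the second is $O(\cN^2)$ in $\la s\ra^{-1}L^2L^2$. Also by \eqref{t4}, $\|\eta\Phi_s\|_{LE^*}\les\cN\|\Phi\|_{LE}$, so this term is absorbed.

For the initial energy, let $Z=\Lambda w$. The first equation in \eqref{evw} reads
\begin{equation}\label{Zeq}
D\Phi=Z_s+\big(\eta+\ell(\tfrac32+\gamma')\big)Z-\ell\Lambda\mu\gamma\gamma'.
\end{equation}
By \eqref{t1}, the coefficient of $Z$ is positive and $O(1/s)$. The last term is $O(\delta^2)$ in $L^2$, with $\delta$ as in Lemma~\ref{l:trans}. Together with \eqref{t2}, this bounds the data for $\phi$ and $\Phi$ by $C\eps$. We conclude that
\begin{equation}\label{LEb}
\|\phi\|_{LE}+\|\Phi\|_{LE}\les\eps+\cN^2.
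\end{equation}

\subsection{The bound for $w$}\label{s:w}

By \eqref{wphi}, the norm $\|\phi\|_{LE}$ controls $\|\Lambda(v,w)\|_{L^2}$, and also the part of $\int\cD\,dt$ where $s\ge s_0$. The norm $\|\Phi\|_{LE}$ controls $\|\partial_s(\Lambda v)\|_{L^2}$ and $\iint_{s\le1}v^2/s^2$. Multiplying \eqref{Zeq} by $Z/s$ and integrating, we get
\[
\|Z/s\|_{L^2}+\|Z_s\|_{L^2}\les\|D\Phi\|_{L^2}+\cN^2.
\]
Thus $\sup_t\|\Lambda(v,w)\|_{H^1}\les\eps+\cN^2$.

It remains to bound $w/s$ and $b/s$ in $L^2L^2$ near the center. By \eqref{evw},
\[
\partial_t(vw)=\theta\Big(\tfrac12\partial_s(v^2+w^2)+\ell(\lambda+\gamma')w^2+\ell(\lambda-3-\gamma')v^2-\ell\mu\gamma\gamma'w\Big).
\]
Multiply by $\zeta/s$, where $\zeta$ is a cutoff supported in $[0,1]$ and equal to $1$ on $[0,\frac12]$. After integrating by parts, the coefficient of $w^2$ is $\gtrsim\zeta s^{-2}$, apart from a term containing $\zeta_s$. Therefore
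\[
\iint_{s\le\frac12}\frac{w^2}{s^2}\les\sup_t\int_0^1\frac{|vw|}s\,ds+\iint_{s\le1}\frac{v^2+X^3}{s^2}+\iint_{\frac12\le s\le1}w^2\les\eps^2+\cN^3.
\]
The bound for $b$ follows from \eqref{t3}. This proves \eqref{boot}.

\subsection{Higher time derivatives}

Suppose now that $T^*<\infty$. We work on $[T_0,T]$, where $T_0=\max(0,T^*-1)$ and $T<T^*$. Let
\[
\cD_J=\sum_{j\le J}\int\frac{|D^j(v,w,b)|^2}{s^2}\,ds,\qquad
\cN_J^2=\sum_{j\le J}\sup_t\|\Lambda D^j(v,w)\|_{H^1}^2+\int\cD_J\,dt.
\]
Fix a large absolute integer $J_0$, on which $\eps_0$ may depend. We claim that $\cN_J$ is bounded uniformly in $T$ for $J\le J_0$. This holds for $J=0$. Assume it for $J-1$, and let $C_*$ denote constants which depend on that bound and on the solution at $T_0$.

We first extend Lemma~\ref{l:trans}. By \eqref{evw} we have $\|\Lambda D^J(v,w)\|_{L^2}\le C_*$. For $s\ge s_0$, the evolution equations in \eqref{eb} and \eqref{emu} express $D^Jb$ and $D^J\mu$ through lower order quantities. For $s\le s_0$, we apply $D^J$ to the two radial equations and use \eqref{comm}. This gives linear equations with the same principal coefficients as before, up to $O(\eps/s)$. We solve first for $D^Jb$, starting from $s_0$, and then for $D^J\mu$, starting from the center. The proof of Lemma~\ref{l:trans} then shows two things:
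\begin{itemize}
\item $D^Jb$ obeys the bounds for $b$, with $D^Jw$ in place of $w$, up to lower order terms;
\item $D^J\mu$ obeys the quadratic bounds for $\mu$, with at most $J$ derivatives distributed between the two factors.
\end{itemize}

Now apply $D^J$ to the second equation in \eqref{two}, and set $\Phi_j=D^j\Phi$. Then $(D^2-\partial_s^2+U_1)\Phi_J$ is a sum of terms of three kinds.

(i) Terms $D^j\eta\,\partial_s\Phi_{J-j}$ with $0\le j\le J$. We place $\partial_s\Phi_{J-j}$ in $L^\infty L^2$. As in \eqref{t4}, the norm $\|D^j\eta\|_{L^1L^\infty}$ is $O(\eps)$ for $j=0$, at most $C_*$ for $0<j<J$, and at most $C\cN_J+C_*$ for $j=J$.

(ii) Terms $r^{3/2}\ell^2\partial_b^iG\,D^{j_1}b\cdots D^{j_i}b$, where $i\ge2$, $1\le j_1\le\dots\le j_i\le J$ and $\sum j_l=J+1$. For $s\ge1$ these are of lower order. For $s\le1$ we place the middle factors in $L^\infty$. Since $D^{j_1}b=\ell D^{j_1-1}v$, we have
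\[
\|s^{-\frac12}D^{j_1}b\,D^{j_i}b\|_{L^2(0,1)}\le\|D^{j_1}b\|_{L^2(0,1)}\sup_{s\le1}s^{-\frac12}|D^{j_i}b|\les\cD_{j_1-1}^{\frac12}\cD_{j_i}^{\frac12}+C_*\cD_{J-1}.
\]
If $j_i=J$, then $i=2$ and $j_1=1$, so the other factor is $\cD_0^{1/2}$.

(iii) Terms of the same form as those in $F_1$, with $J$ derivatives distributed among the factors. Here we use that, by \eqref{eb}, \eqref{emu} and \eqref{eeta}, $F_1$ is a function of $(s,b,v,w,\mu)$ which involves no derivatives. These terms are estimated as in Section~\ref{s:src}, with the polarized form of \eqref{t5}. If one factor carries all $J$ derivatives, then the remaining factors give $O(\eps)$.

In all three cases the $LE^*$ norm is at most $C\eps\cN_J+C_*$. By Lemma~\ref{l:lin}, the same bound holds for $\|\Phi_J\|_{LE}$. The pair $D^J(v,w)$ solves \eqref{evw}, up to commutator and Leibniz terms. In these, every top order factor is again multiplied by a small factor or has already been bounded. So the two multiplier arguments of Section~\ref{s:w} apply to $D^Jw$, and give
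\[
\cN_J^2\le C\eps\cN_J^2+C_*\cN_J+C_*.
\]
This proves the claim. In particular, $D^j(v,w,b,\mu)$ is bounded pointwise up to $T^*$ for $j\le J_0$.

\subsection{Regularity at the center}

Away from the center, \eqref{eb}--\eqref{eeta} convert $D$ derivatives into $s$ derivatives. This bounds the second norm in \eqref{cont}. For the first norm we use the radial equations
\begin{gather*}
rw_r+(\lambda+\gamma')w=\ell^{-2}D^2b+\mu\gamma\gamma',\\
r\mu_r+\lambda\mu=2\chi(v^2+w^2),\qquad rb_r=\Gamma b+w.
\end{gather*}
Each step below is applied to $D^j$ of these equations, inductively in $j$. It reduces the available range of $j$ by at most two.

Suppose that $D^jb=O(r^\beta)$ with $\beta\ge0$. Then $D^jv=O(r^{\beta+1})$. Integrating the second equation from the center gives
\[
\mu\les r^{2\beta+2}+\eps\sup_{[0,r]}|w|.
\]
The first equation then gives $w=O(r^{\beta+2})$, and hence $\mu=O(r^{2\beta+2})$. The same holds for $D^jw$ and $D^j\mu$. We start with $\beta=0$. Since $\Gamma$ is close to $2$ near the center, the third equation, integrated inward, gives $\beta=1$. Then $\Gamma=2+O(r)$ and $w=O(r^3)$, which gives $\beta=2$.

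Let $\xi=r^2$. We have shown that $u=B/\xi$, $\hat w=w/\xi^2$ and $\hat\mu=\mu/\xi^3$ are bounded, together with their $D$ derivatives. They solve
\begin{gather*}
2u_\xi=\hat w+f_1,\qquad \partial_\xi\log\theta=f_2,\\
2\xi\hat w_\xi+8\hat w=W_0^{-2}D^2u+\xi f_3,\qquad
2\xi\hat\mu_\xi+8\hat\mu=2W_0^{-2}(Du)^2+\xi f_4,
\end{gather*}
where the $f_i$ are smooth functions of $(\xi,u,Du,\hat w,\hat\mu)$.

Suppose that $D^j(u,\hat w,\hat\mu)$ is bounded in $C^l_\xi$. The equations show that $D^ju$, $\xi D^jf_3$ and $\xi D^jf_4$ are bounded in $C_\xi^{l+1}$. The bounded solution of $\xi z_\xi+4z=f$ is $z=\int_0^1f(\tau\xi)\tau^3d\tau$. Hence $D^j(\hat w,\hat\mu)$ is also bounded in $C^{l+1}_\xi$. If $J_0$ is large enough, ten such steps bound \eqref{cont}. This contradicts $T^*<\infty$, and Proposition~\ref{p:global} is proved.

\section{Analysis of the static solutions}\label{s:static}

Near infinity, the static solutions with $n,c\to1$ form a two parameter family. We show that \eqref{pos} selects the metrics $g_k$.

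\begin{proposition}\label{p:static}
Let $g$ be a static solution of \eqref{E} for large $r$, with $b\to0$, $\mu\to0$ and $n\to1$ at infinity. Extend it inward as long as it is smooth with $\alpha>0$ and $W>0$. Assume that $W\ge\alpha$ on this maximal interval. Then $g=g_k$ for some $k\ge0$, the interval is $(r_k,\infty)$, and $\lim_{r\to\infty}m$ equals the right side of \eqref{Mk}.
\end{proposition}

\begin{proof}
The static equations are integrable \cite{DM}. Define $\tau$ by $d\tau=-dr/(\alpha na^2c)$, with $\tau=0$ at infinity. In this proof primes denote $\tau$ derivatives. The Ricci equations in the directions of symmetry are
\[
(\log n)''=0,\qquad(\log a)''=(nac)^2-\tfrac12(nc^2)^2,\qquad(\log c)''=\tfrac12(nc^2)^2.
\]
Set $x_1=nac$, $x_2=nc^2$, $y_j=-x_j'/x_j$ and $k=-n'/n$. Then $k$ is constant. The other two equations and the radial constraint become
\begin{equation}\label{toda}
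y_j'=-x_j^2,\qquad 4y_1^2-y_2^2-3k^2=4x_1^2-x_2^2.
\end{equation}
Each $y_j^2-x_j^2$ is constant. As $\tau\to0$ we have $x_1\to\infty$ and $x_2\to1$. From $r^3=8a^2c$ we find
\begin{equation}\label{aW}
\tfrac34nr^2\alpha=A:=4y_1-y_2-3k,\qquad\tfrac34nr^2W=4x_1-x_2.
\end{equation}
Let $(0,\tau_*)$ be the maximal interval of existence for \eqref{toda}.

We claim that $A>0$ on this interval. At a first zero $\tau_1$ we would have $0\ge A'=x_2^2-4x_1^2$. But when $A=0$, the constraint reads $-\frac34(y_2-k)^2=4x_1^2-x_2^2$. Hence $y_1=y_2=k$ and $x_2=2x_1$ at $\tau_1$. So $\log(x_2/2x_1)$ vanishes there together with its derivative, while its second derivative $x_2^2-x_1^2$ is positive. It follows that $A'>0$ just before $\tau_1$. This is impossible at a first zero, and the claim is proved. By the hypothesis and continuity, we now have $W\ge\alpha>0$ on all of $(0,\tau_*)$.

Next, $\tau_*=\infty$. Otherwise some $x_j$ blows up, with $x_j\sim-y_j\sim(\tau_*-\tau)^{-1}$. If $x_1$ blows up then $A\to-\infty$. If only $x_2$ blows up then $W$ becomes negative. Both are excluded.

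Global existence in \eqref{toda} forces $x_j\to0$ and $y_j\to k_j\ge0$ as $\tau\to\infty$. Passing to the limit in $W\ge\alpha$ and in the constraint, we get
\[
4k_1\le k_2+3k,\qquad 4k_1^2=k_2^2+3k^2.
\]
This is the equality case of the Cauchy--Schwarz inequality, so $k=k_1=k_2\ge0$. Hence
\[
n=e^{-k\tau},\qquad x_1=\frac k{\sinh k\tau},\qquad x_2=\frac k{\sinh k(\tau+\tau_0)},\qquad\sinh k\tau_0=k.
\]
For $k=0$ this means $x_1=1/\tau$ and $x_2=1/(\tau+1)$. With $\rho=ac$ we recover \eqref{gk}. Finally $\lim m=\lim2r^2(W-\alpha)$, which we evaluate from \eqref{aW} at $\tau=0$.
\end{proof}

\section{The final state for large data}\label{s:final}

Here we prove Theorem~\ref{t:large}. Constants may depend on the solution, and $S$ is as in Lemma~\ref{l:far}.

Set $p_\pm=D\phi\pm\phi_s$. From \eqref{beq}, \eqref{emu} and \eqref{wphi} we obtain
\begin{align}
(\partial_s\mp D)p_\pm&=\mp F-\eta p_\pm,\label{ep}\\
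(\partial_s\pm D)m&=2\Lambda^2(w\pm v)^2+Q,\qquad \Lambda(w\pm v)=\pm p_\pm-\ell\big(\tfrac32+\Gamma\big)\phi,\label{em}
\end{align}
where
\begin{align*}
F&=-V\phi-\tfrac32\ell\eta\phi+r^{\frac32}\ell^2\big(G(b,s)-G(0,s)-G_b(0,s)b+\mu G(b,s)\big),\\
Q&=\Lambda^2\big(\lambda_0\log\chi-2(1-\gamma^2)\mu\big).
\end{align*}
We view $F$, $Q$, $\eta$ as functions of $(s,\phi,m)$. For $s\ge S$, Lemma~\ref{l:far} gives
\begin{equation}\label{farb}
|F|\les s^{-\frac52},\qquad|Q|+|\eta|\les s^{-2},\qquad 0\le m\les1,\qquad\|p_\pm(t)\|_{L^2(S,\infty)}\les1.
\end{equation}
If $(\phi,m)$ lies in a bounded set and $s$ is large, then also
\begin{equation}\label{Lip}
|F|+|\nabla_{\phi,m}F|\les s^{-3},\qquad|\nabla_{\phi,m}Q|+|\nabla_{\phi,m}\eta|\les s^{-2}.
\end{equation}

The radial null rays solve $ds/dt=\pm\theta$. In $s\ge S$ we have $\theta\approx1$, and $\theta_s$ is uniformly integrable along the rays. So the flow along either family distorts lengths on transversal curves only by bounded factors.

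\subsection{The radiation vanishes at late times}

Integrate \eqref{ep} along rays in the direction of increasing $s$. This gives
\begin{equation}\label{ray}
|p_\pm(t,s)|\les|p_\pm(t',s')|+s^{-\frac32},\qquad s'\ge s\ge S.
\end{equation}
For $p_+$ we follow the incoming ray back to $t'=0$. For $p_-$ we follow the outgoing ray to an arbitrarily late time $t'$. By the last bound in \eqref{farb},
\begin{equation}\label{norad}
\int_0^\infty\big(|p_\pm(t,s)|-Cs^{-\frac32}\big)_+^2\,dt\les1,\qquad s\ge S.
\end{equation}

Fix a sequence $t_i\to\infty$. For a function of $t$, define the seminorms
\[
[f]_q=\sup_{I}\ \limsup_{i\to\infty}\|f\|_{L^q(t_i+I)},
\]
where $I$ ranges over all unit intervals. Note that $[f]_\infty\le[f]_1+[f_t]_1$. By \eqref{norad}, at each $s\ge S$ we have
\begin{equation}\label{p32}
[p_\pm]_2+[\phi_s]_2+[\phi_t]_2\les s^{-\frac32}.
\end{equation}
Also by \eqref{norad}, the $L^2$ norms of $p_\pm$ on unit time intervals are uniformly bounded. So Fatou's lemma allows us to move these seminorms inside integrals over bounded ranges of $s$.

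\subsection{The far region}

By \eqref{p32}, $[\phi(s)-\phi(s')]_\infty\les s^{-1/2}$ for $s'\ge s$. Pass to a subsequence along which $\phi(t_i,j)$ and $m(t_i,j)$ converge for every integer $j\ge S$. On a fixed interval $t_i+I$, the difference $\phi(t,j)-\phi(t_i,j)$ is $O_I(j^{-3/2})$ for large $i$. Letting $s'=j\to\infty$, we find a constant $\phi_*$ with
\[
[\phi(s)-\phi_*]_\infty\les s^{-\frac12}.
\]
Then $[v]_2+[w]_2\les s^{-1}$, and \eqref{em} gives $[m_s]_1+[m_t]_1\les s^{-2}$. In the same way we find a constant $m_*$ with
\[
[m(s)-m_*]_\infty\les s^{-1}.
\]

By \eqref{Lip} and the contraction principle, for large $s$ there is a static solution $(\bar\phi,\bar m)$ of \eqref{ep}--\eqref{em} which tends to $(\phi_*,m_*)$ and has $\bar p_\pm=O(s^{-2})$. Bars will refer to this solution, with $\bar\theta(\infty)=1$. Let
\[
\Delta_1(s)=\sum_\pm[p_\pm-\bar p_\pm]_2,\qquad\Delta_2(s)=[\phi-\bar\phi]_\infty+[m-\bar m]_\infty.
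\]
Both tend to zero as $s\to\infty$. Since $D\bar p_\pm=0$, we have
\[
(\partial_s\mp D+\eta)(p_\pm-\bar p_\pm)=\mp(F-\bar F)-(\eta-\bar\eta)\bar p_\pm.
\]
We integrate this along rays from infinity, and we integrate the equations for $\phi_s$ and $m_s$ at fixed time. Using \eqref{Lip} and $[f]_\infty\le[f]_1+[f_t]_1$, we obtain
\[
\Delta_1(s)\les\int_s^\infty x^{-3}\Delta_2\,dx,\qquad
\Delta_2(s)\les\Delta_1(s)+\int_s^\infty\big(\Delta_1+x^{-2}\Delta_2\big)\,dx.
\]
Hence $\sup_{[s,\infty)}\Delta_2\les s^{-1}\sup_{[s,\infty)}\Delta_2$. So $\Delta_1=\Delta_2=0$ for all large $s$. Since $\log\theta=-\int_s^\infty\eta$, we also have $[\theta-\bar\theta]_\infty=0$ there.

\subsection{Propagation inward}

Let $s_2$ be large. Let $0<s_1<s_2$ be such that the static solution extends smoothly to $[s_1,s_2]$, with $\bar\alpha>0$ and $\bar W>0$. Fix $R>0$ and $K=2\max\bar\theta^{-1}$. On the intervals $|t-t_i|\le R+K(s-s_1)$, define
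\[
d_i(s)=\|(v,w-\bar w)\|_{L^2_t}+\|(b-\bar b,\mu-\bar\mu,\theta-\bar\theta)\|_{L^\infty_t}.
\]
We have just shown that $d_i(s_2)\to0$.

Suppose that $d_i$ is small on $[s,s_2]$, and write $\tilde w=w-\bar w$. By \eqref{evw},
\[
\partial_s\big(\theta(v^2+\tilde w^2)\big)=2\partial_t(v\tilde w)+O\big(v^2+\tilde w^2+|b-\bar b|^2+|\mu-\bar\mu|^2\big).
\]
We integrate over the trapezoid between $s$ and $s_2$. The lateral terms have a favorable sign because $K\theta\ge1$. This bounds the first norm in $d_i(s)$. The radial equations in \eqref{eb} and \eqref{emu} bound $b-\bar b$ and $\mu-\bar\mu$ in $L^1_t$, and the evolution equations bound their time derivatives in $L^1_t$. The difference $\theta-\bar\theta$ is bounded by \eqref{eeta}. Altogether,
\[
d_i(s)^2\les d_i(s_2)^2+\int_s^{s_2}d_i^2\,dx.
\]
By Gronwall's inequality and continuity, $d_i\to0$ uniformly on $[s_1,s_2]$.

In particular $\bar\mu\ge0$ on every such interval. By Proposition~\ref{p:static}, the static solution is $g_k$, where $k$ is determined by $m_*$. Along the subsequence, we have convergence to $g_k$ on compact subsets of $r>r_k$. By Lemma~\ref{l:far}, the convergence is uniform up to infinity.

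\subsection{Uniqueness of the limit}

By \eqref{em} and \eqref{farb}, the bounded function $m-C/s$ increases with $s$ along both families of rays in $s\ge S$. Hence it has a limit along each outgoing ray, and the Bondi mass is defined. Joining two outgoing rays by an incoming ray at large $s$, we see that the Bondi mass is nonincreasing.

Consider the outgoing ray from $(t_i,s)$, parametrized by the radial coordinate $x\ge s$. Along it $d\phi/dx=p_+$. Hardy's inequality and \eqref{ray} give
\[
\int_s^\infty\Big(p_+^2+\frac{\phi^2}{x^2}\Big)dx\les\frac{\phi(t_i,s)^2}s+s^{-2}+\|p_+(0)\|^2_{L^2(t_i/C,\infty)}.
\]
By \eqref{em}, the Bondi mass of this ray differs from $m(t_i,s)$ by $O(1/s)+o(1)$ as $i\to\infty$. Letting $i\to\infty$ and then $s\to\infty$, we get $m_*=\cM_\infty$. The right side of \eqref{Mk} is strictly increasing in $k$. So the limit $g_k$ does not depend on the sequence $t_i$, and Theorem~\ref{t:large} follows.

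\section{Conclusion}\label{s:concl}

It remains to prove the convergence and the completeness in Theorem~\ref{t:small}. We consider $t\ge0$.

\subsection{Convergence}

We apply Theorem~\ref{t:large}. For $k>0$, the function $\chi$ of $g_k$ is unbounded at the horizon, where $\alpha=0$ and $W>0$. Our solution has $\mu\les\eps^2$. Hence $k=0$ and $\cM_\infty=0$, and $b$, $\mu$, $\theta-1$ tend to zero uniformly in $s\ge1$.

For the remaining region, let
\[
h(t)=\sup_{s\le1}\big(|b|^3+\mu^2\big)+\int_0^1\frac{b^2+\mu}s\,ds.
\]
By \eqref{eb}, \eqref{emu} and \eqref{t4}, we have $h+|h_t|\les\cD$, which is integrable. So $h\to0$. By \eqref{eeta}, also $\int_0^1|\eta|\,ds\to0$. Thus $b$, $\mu$, $\theta-1$ tend to zero uniformly in $s\ge0$. Since $\alpha=W\chi^{-1/2}$ and $n=\theta W_0/\alpha$, this is the stated convergence.

\subsection{Geodesic completeness}

The functions $n$ and $\alpha/W_0$ are $1+O(\eps)$. So the slices $t=\mathrm{const}$ are Cauchy surfaces. Let $e_0=n^{-1}\partial_t$ and $e_1=\alpha\partial_r$. Consider a future inextendible causal geodesic with affine parameter $\tau$ and rest mass $m_0\ge0$. Denote the components of its tangent along $e_0,e_1$ by $E,p$. By symmetry there are constants $J_1,J_2\ge0$ such that
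\[
E^2-p^2=\mathcal U:=m_0^2+J_1a^{-2}+J_2c^{-2}.
\]
The geodesic equations are $dt/d\tau=E/n$ and
\begin{align*}
\frac{dE}{d\tau}&=-Ep\,e_1\log n+p^2e_0\log\alpha+\tfrac12e_0\,\mathcal U,\\
\frac{dp}{d\tau}&=-E^2e_1\log n+Ep\,e_0\log\alpha-\tfrac12e_1\,\mathcal U.
\end{align*}
By \eqref{eb}, \eqref{emu} and \eqref{t1}, each of $e_1\log n$, $e_0\log\alpha$, $e_0\log a$ and $e_0\log c$ is $O(\eps/s)$. Therefore
\begin{equation}\label{logE}
\Big|\frac d{dt}\log E\Big|\les\frac\eps s.
\end{equation}
Near the center, $s\,e_1\log a$ and $s\,e_1\log c$ are $1+O(\eps+s^2)$. So for a small absolute constant $s_*$ we have
\begin{equation}\label{conv}
\frac d{dt}\frac{sp}E=1-\frac{m_0^2}{E^2}+O(\eps+s^2)\ge\frac12-\frac{m_0}E,\qquad s\le s_*.
\end{equation}

Along the geodesic $t\to\infty$. Suppose that its affine length is finite, so that $\int^\infty dt/E<\infty$. By \eqref{logE}, $\log E$ is Lipschitz in $t$ while $s\ge s_*/2$. Hence $E\to\infty$ as $t\to\infty$ within the set of times where $s\ge s_*$. On this set $\mathcal U$ is bounded, so $|p|/E\to1$. Thus at late times the geodesic moves monotonically in $s\ge s_*$, with speed close to $1$.

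By \eqref{conv} it cannot remain in $s\le s_*$ forever, and it leaves this region with $p\ge0$. So it eventually moves outward, with $s\approx t$. Now \eqref{logE} gives $E\les t^{C\eps}$, which contradicts $\int^\infty dt/E<\infty$. The proof of Theorem~\ref{t:small} is complete.

\end{document}
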